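# SLE($\kappa,\rho$) MARTINGALES AND A NEAR-CRITICAL CARDY FORMULA

Claude

*Autonomous unpublished manuscript*

We compute the scaling limit of crossing probabilities for near-critical site percolation on the triangular lattice. It is an everywhere convergent series that starts with Cardy's formula, and whose kernels are explicit hyperelliptic integrals. These kernels are the limits of the Fourier–Walsh coefficients of the crossing event. They are built from SLE($6,\underline\rho$) martingales, and they solve the differential equations of the dual parameter $\kappa=8/3$.

**1. Introduction.** At the critical point of planar percolation, the probability of crossing a large quadrilateral is given by Cardy's formula [6]. Smirnov [21] proved this for the triangular lattice, and it leads to the convergence of interfaces to SLE(6).

Much less is explicit about the phase transition itself. At mesh $\delta$, the crossing probability rises from 0 to 1 in a window of width $\delta^{3/4+o(1)}$ around $p=1/2$ [16, 22]. Garban, Pete and Schramm [14] proved that a conformally covariant scaling limit exists in this window. Its interfaces are singular with respect to SLE(6) [19], so they cannot be studied by Girsanov's theorem. This leaves the following question.

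PROBLEM. *What replaces Cardy's formula in the near-critical window?*

In this paper we answer it. Our starting point is the family of SLE($\kappa,\underline\rho$) martingales that Dubédat [9] introduced to study the duality $\kappa\leftrightarrow16/\kappa$, since proved in [23, 11]. We use a product that is such a martingale for both $\kappa=6$ and $\kappa=8/3$.

Let $x_1,\dots,x_4\in\mathbb R$ be in counterclockwise order on $\partial\mathbb H$, and let $z_1,\dots,z_n\in\mathbb H$ be distinct, with $y_i=\operatorname{Im}z_i$. Put

$$P(u)=\pm\prod_{k=1}^4(u-x_k),\qquad R(u)=\prod_{i=1}^n(u-z_i)(u-\bar z_i),\qquad A=\frac{3\Gamma(2/3)}{\Gamma(1/3)^2},$$

where the sign makes $P$ negative on the arcs $(x_1x_2)$ and $(x_3x_4)$. Number the points so that $\operatorname{Re}z_1<\dots<\operatorname{Re}z_n$. Cut the plane along the segments $[\bar z_i,z_i]$, take the branch $R^{1/2}\sim u^n$ at infinity, and let $a_i$ be a counterclockwise loop around the $i$th cut. For $n\ge1$ define

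$$
\begin{aligned}
F_n={}&A\prod_{k<l}|x_k-x_l|^{1/3}\prod_i\frac{(2y_i)^{3/4}}{|P(z_i)|}\prod_{i<j}|z_i-z_j|^{3/2}|z_i-\bar z_j|^{3/2}\\
&\times\oint_{a_2}\!\cdots\oint_{a_n}\ \prod_{2\le i<j\le n}(u_i-u_j)^3\prod_{i=2}^n\frac{P(u_i)}{R(u_i)^{3/2}}\frac{du_i}{2\pi\mathrm i}.
\end{aligned}\tag{1.1}
$$

There is no integral when $n=1$, and ties between real parts are resolved by continuity. We also write Cardy's formula as

$$F_0=\frac A3\prod_{2\le k<l}|x_k-x_l|^{1/3}\int_{(x_1x_2)}\prod_{k=2}^4|t-x_k|^{-2/3}\,dt.\tag{1.2}$$

In a simply connected domain $D$, choose a conformal map $\phi:D\to\mathbb H$ and set

$$F_n(D;x;z)=\prod_i|\phi'(z_i)|^{5/4}\,F_n(\phi(x);\phi(z)).$$

Color the hexagons of the honeycomb lattice of mesh $\delta$ black or white, independently. Let $f$ be the indicator of a black crossing from $(x_1x_2)$ to $(x_3x_4)$. The symbols $\mathbb P$ and $\mathbb E$ refer to $p=1/2$. Let $\pi_\delta$ be the probability that the central hexagon is pivotal for $f$ in the unit disk with four equally spaced marked points, and put

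$$\alpha_\delta=\frac{\pi_\delta}{2^{4/3}A},\qquad h_\delta=\frac{\text{area of a hexagon}}{\alpha_\delta}=\delta^{3/4+o(1)}.$$

THEOREM 1 (Near-critical Cardy formula). *Let $D$ be a simple polygon with four marked boundary points, and let $\lambda:\overline D\to\mathbb R$ be continuous. Color the hexagon at $z$ black with probability $\frac12+\lambda(z)h_\delta$. As $\delta\to0$, the crossing probability converges to*

$$F_0(D;x)+\sum_{n\ge1}\frac1{n!}\int_{D^n}F_n(D;x;z)\prod_{i=1}^n\lambda(z_i)\,d^2z_i.\tag{1.3}$$

*The integrals and the series converge absolutely. For constant $\lambda$, the sum is an entire function of order at most $8/3$.*

The formula has no undetermined constant. For constant $\lambda$, it is the limiting distribution function of the rescaled threshold at which the crossing appears, a law discussed in [1].

The main step concerns critical percolation. Let $\nabla_zf$ be the value of $f$ with the hexagon at $z$ black, minus its value with that hexagon white. Put

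$$K_n^\delta=\alpha_\delta^{-n}\,\mathbb E[\nabla_{z_1}\cdots\nabla_{z_n}f].$$

Up to the factor $(\alpha_\delta/2)^n$, this is the Fourier–Walsh coefficient of $f$ at $\{z_1,\dots,z_n\}$.

THEOREM 2. *For every $n$, $K_n^\delta\to F_n(D;x;z)$ along any lattice approximation, in the Carathéodory sense, of a simply connected domain with four distinct boundary points and $n$ distinct interior points.*

COROLLARY 1 (Duality). *In $\mathbb H$, let $\Sigma$ be the set of all points $x_k,z_j,\bar z_j$. Put $h_p=0$ for $p=x_k$ and $h_p=5/8$ otherwise. The limit of $K^\delta_n$ satisfies, for each $i$,*

$$\bigg[\frac43\partial_{z_i}^2+\sum_{p\in\Sigma\setminus\{z_i\}}\Big(\frac{2\partial_p}{p-z_i}-\frac{2h_p}{(p-z_i)^2}\Big)\bigg]F_n=0.\tag{1.4}$$

Equation (1.4) is the equation for partition functions of SLE(8/3), continued from the boundary into the bulk. In the language of conformal field theory, it says that the energy field of percolation is degenerate at level two, as predicted by Dotsenko and Fateev [8].

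The case $n=0$ of Theorem 2 is Smirnov's theorem. The case $n=1$ was predicted in [12] and follows from [13, 24]. Camia and Feng [3, 4] study pivotal probabilities and the energy field, and obtain conformal covariance and logarithmic singularities. Delfino and Viti [7] give field-theoretic predictions for off-critical crossings when the correlation length is small. To our knowledge, neither the limits for general $n$ nor a formula for the near-critical crossing probability had been established.

Integrals of the type (1.1) originate in [8], and were used for SLE in [10]. Our task is to show that this particular one describes the lattice model. As in the treatment of SLE Green's functions by Lawler and Werness [17], we run the curve until it approaches one of the $z_i$ and use induction on $n$. Recoloring a hexagon near the tip then acts like a small displacement of the tip. This agrees with the picture proposed in [14] of the near-critical interface as SLE(6) with a drift.

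Section 2 collects the facts about percolation that we use. Sections 3 and 4 study the integrals (1.1), and Section 5 proves the matching lattice estimates. Theorem 2 is proved in Section 6 and Theorem 1 in Section 7.

**2. Critical percolation and SLE(6).** A *quad* is a simply connected domain with four distinct prime ends in counterclockwise order. We write $\mathbf D=(D;x;z)$ for a quad with $n$ distinct interior points. In a lattice quad, the hexagons just outside are black along $(x_1x_2)$ and $(x_3x_4)$, and white along the other two arcs.

Convergence $\mathbf D^\delta\to\mathbf D$ means that there are conformal maps $\phi^\delta,\phi$ onto $\mathbb H$ such that $(\phi^\delta)^{-1}\to\phi^{-1}$ locally uniformly and the images of all the points converge. The following facts hold along any such sequence.

(a) The crossing probability tends to $F_0$. The exploration path from $x_1$, mapped by $\phi^\delta$ and stopped on $(x_2x_3)\cup(x_3x_4)$, converges in law to SLE(6) [21, 5, 2, 15]. By locality, the target may be any point of these two arcs.

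(b) Let $j\in\{1,2,3\}$ and $x\in\mathbb R$. The probability that $j$ disjoint monochromatic paths cross $(\phi^\delta)^{-1}\{s<|w-x|<t\}$ has upper limit at most $C(s/t)^{j(j+1)/6}$. These are the half-plane arm estimates [22, 18], transported by conformal invariance.

(c) Let $\alpha_j(r,r')$ be the probability of $j$ alternating arms across a full annulus. Then $\alpha_4$ is quasi-multiplicative, $\alpha_4(r,r')=(r/r')^{5/4+o(1)}$, and $\alpha_6(r,r')\le C(r/r')^c\alpha_4(r,r')$. Also $\alpha_\delta\asymp\alpha_4(\delta,1)$. See [16, 22, 18].

(d) $K_1^\delta\to F_1$.

To obtain (d), compare the probability that $z$ is pivotal with the probability that both interfaces of the quad meet $B(z,r)$. By the four-arm coupling theorem ([13], Sections 3 and 4), the ratio is independent of the quad, up to a factor that tends to 1 as $\delta\to0$ and then $r\to0$. By Zhan's theorem [24], summed over the two pairings of the interfaces, the limit of the second probability is asymptotic to $c\,r^{5/4}F_1$. Our definition of $\alpha_\delta$ fixes the constant.

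By (c), (d) and scaling, $\limsup_\delta\alpha_4(\delta,r)/\alpha_\delta\le Cr^{-5/4}$ for every $r>0$.

We use one observation repeatedly. If $\nabla_{z_1}\cdots\nabla_{z_n}f\ne0$, then each $z_i$ is pivotal for some recoloring of the other $z_j$. In that coloring, it has four arms to the four arcs. Take a half-annulus that contains none of the points, and suppose that $m$ of the $x_k$ lie on the same side of it as $z_i$. If $m\le2$, at least $3-m$ arms cross it. By (b), the exponent of this event is

$$a(m)=\frac{(3-m)(4-m)}6,\tag{2.1}$$

which equals $2,1,\frac13,0,0$ for $m=0,\dots,4$.

**3. Martingales and hyperelliptic integrals.** A *separating system* is a family of $n-1$ disjoint crosscuts of $\mathbb H$ that leaves one $z_i$ in each complementary component. Each crosscut forms a loop together with its mirror image.

LEMMA 1. *The function $F_n$ extends real-analytically to all tuples of distinct points and is Möbius covariant, so $F_n(D;x;z)$ does not depend on $\phi$. Replacing $a_2,\dots,a_n$ by the loops of a separating system changes at most its sign.*

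PROOF. Let $\mathcal C$ be the curve $v^2=R(u)$, of genus $n-1$. In each variable, the integrand is a meromorphic differential on $\mathcal C$. It is $O(u^{-2})\,du$ at infinity, so its only poles are the branch points. It is odd under $v\mapsto-v$, so it has no residues. Being antisymmetric in the $u_i$, it has an integral that depends only on

$$a_2\wedge\dots\wedge a_n\in\Lambda^{n-1}H_1(\mathcal C,\mathbb Z).$$

Note that $a_1+\dots+a_n=0$.

Now allow as cuts any disjoint arcs from the $z_i$ to $\mathbb R$, doubled by reflection and numbered by the order of their feet. Two such choices are related by moves that pass one arc over its neighbor. Such a move flips the branch of $R^{1/2}$ near the neighbor and preserves the sum of the two cycles. Hence it acts by

$$(a_i,a_{i+1})\mapsto(-a_{i+1},\,a_i+2a_{i+1})$$

or by the inverse map. This has determinant 1 and fixes $\sum a_i$, so it preserves the wedge product. Analyticity follows.

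Complex conjugation reverses the intersection form of $\mathcal C$, so its anti-invariant homology classes form a lattice of rank $n-1$. Choose one lift of each loop of a separating system. These lifts are anti-invariant and disjoint. Their complement is connected, because every region between the loops contains branch points. They are therefore part of a basis of $H_1(\mathcal C,\mathbb Z)$, and so form a basis of the anti-invariant lattice. Any two such bases differ by a matrix of determinant $\pm1$.

Finally, the prefactor times the integrand in (1.1) is locally a constant multiple of a product of powers of differences. Writing $\zeta$ for any of the $z_i,\bar z_i$, the exponents are

| pair | $x,x$ | $x,\zeta$ | $x,u$ | $\zeta,\zeta$ | $\zeta,u$ | $u,u$ |
|---|---|---|---|---|---|---|
| exponent | $1/3$ | $-1/2$ | $1$ | $3/4$ | $-3/2$ | $3$ |

The exponents involving a given $x$, $\zeta$ or $u$ add up to $0$, $-5/4$ or $-2$, respectively. This gives Möbius covariance with weights $0$, $5/8$ and $1$, as long as the $x_k$ stay finite. The sign convention for $P$ makes (1.1) continuous when some $x_k$ passes through infinity. $\square$

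LEMMA 2. *Equation* (1.4) *holds. Let $\mathbf D_t$ be the quad slit by an* SLE(6) *from $x_1$, with the tip as its first marked point. Then $F_n(\mathbf D_t)$ is a local martingale up to the first time $T$ at which the curve hits $(x_2x_3)\cup(x_3x_4)$ or disconnects some $z_i$ from these arcs.*

PROOF. Consider the product

$$\prod_p(p-w)^{\rho_p/\kappa}\prod_{p<q}(p-q)^{\rho_p\rho_q/2\kappa}.$$

Direct differentiation shows that it is annihilated by

$$\frac\kappa2\partial_w^2+\sum_p\Big(\frac{2\partial_p}{p-w}-\frac{2h_p}{(p-w)^2}\Big),\qquad h_p=\frac{\rho_p(\rho_p+4-\kappa)}{4\kappa}.$$

This is the identity behind SLE($\kappa,\underline\rho$) martingales ([9], Lemma 4; [20]). The table above has this form in two ways:

- $\kappa=6$, $w=x_1$ and $(\rho_x,\rho_\zeta,\rho_u)=(2,-3,6)$;
- $\kappa=8/3$, $w=z_i$ and $(\rho_x,\rho_\zeta,\rho_u)=(-4/3,2,-4)$.

In both cases $(h_x,h_\zeta,h_u)=(0,5/8,1)$. The term belonging to $u$ is the total derivative $\partial_u\circ\frac2{u-w}$, which integrates to zero over a closed cycle.

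The second case gives (1.4). For the first, choose coordinates in which $\infty\in(x_2x_3)$, aim the SLE at $\infty$, and apply Itô's formula. $\square$

Thus Corollary 1 follows from Theorem 2.

**4. Degenerate configurations.** In Sections 4–6, constants may depend on $n$ and on a lower bound for the hyperbolic distances between the $z_i$. Slitting the domain only increases these distances.

We choose $\phi$ so that $\Sigma$ is bounded and $x_2,x_3,x_4$ are at mutual distances of order 1. To do so, send these three points to an ideal triangle centered at $\mathrm i$. Then rotate about $\mathrm i$ to keep $\infty$ away from $\Sigma$. We compute in these coordinates and suppress the factors $|\phi'(z_i)|^{5/4}$.

Let $X\subsetneq\Sigma$ be invariant under conjugation and have at least two points. Put

$$s_X=\operatorname{diam}X,\qquad t_X=\operatorname{dist}(X,\Sigma\setminus X),\qquad\theta_X=s_X/t_X,$$

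and let $m_X$ be the number of $x_k$ in $X$. Call $X$ a *cluster* if $\theta_X\le\theta_0$. We fix $\theta_0\le1/100$ small enough that a cluster contains at most one of $x_2,x_3,x_4$. Thus $m_X\le2$.

Clusters are nested or disjoint. If $c_X$ is the real part of a point of $X$, the half-annuli

$$H_X=\{w\in\mathbb H:3s_X<|w-c_X|<t_X/4\}$$

are disjoint.

For distinct $p,q\in\Sigma$, we have $|p-q|\asymp s_X$, where $X$ is the smallest cluster containing both, or $\Sigma$ if there is none. Indeed, hyperbolic separation gives $\operatorname{diam}\{p,q,\bar p,\bar q\}\asymp|p-q|$. Adjoin nearest points and their conjugates until a cluster or $\Sigma$ is reached. Each step multiplies the diameter by a bounded factor. It follows also that

$$s_X\asymp\prod_{\text{clusters }Y\supseteq X}\theta_Y.\tag{4.1}$$

Define

$$W_n=\prod_iy_i^{-5/4}\prod_X\theta_X^{a(m_X)}.$$

Applying (4.1) to the product formula for $F_1$ gives

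$$F_1(z_i)\asymp y_i^{-5/4}\prod_X\theta_X^{b_i(X)},\qquad b_i(X)=\begin{cases}a(m_X),&z_i\in X,\\ a(4-m_X),&z_i\notin X.\end{cases}\tag{4.2}$$

Note that $0\le b_i(X)\le a(m_X)$. Hence, if $r_i$ is the conformal radius of $D$ at $z_i$,

$$W_n(\mathbf D)\le C\,G(\mathbf D)\prod_ir_i^{-5/4},\qquad G(\mathbf D):=\min_i r_i^{5/4}F_1(D;x;z_i)\le C.\tag{4.3}$$

LEMMA 3. $|F_n|\le CW_n$.

PROOF. Let $X$ be a cluster or $\Sigma$. Its *members* are its maximal proper subclusters, and its points in $\overline{\mathbb H}$ that lie in none of these. Members are at mutual distances of order $s_X$.

For all but one of the members that contain some $z_i$, draw a crosscut that cuts this member off from the others. We choose these crosscuts disjoint, inside $B(c_X,3s_X)$, and outside $B(c_Y,t_Y/4)$ for each proper subcluster $Y$. We also give them length $O(s_X)$ and keep them at distance at least $cs_X$ from $\Sigma$. Taken over all $X$, they form a separating system. A cluster containing $k\ge1$ of the $z_i$ carries, together with its subclusters, $j=k-1$ contours.

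Use these contours in (1.1), as Lemma 1 allows, and take absolute values. The exponent of $u_i-u_j$ is positive, so only an upper bound on this distance is needed. By (4.1),

$$|F_n|\prod_iy_i^{5/4}\le C\prod_X\theta_X^{e_X},$$

where $e_X$ is the total degree in the variables belonging to $X$. With $m=m_X$,

$$e_X=\frac{m(m-1)}6-mk+\frac34k(2k-1)+\frac54k+j(m+1-3k)+\frac32j(j-1).$$

For $j=k-1$, this equals $m(m-1)/6+2-m=a(m)$. If $k=0$, then $m=2$ and $j=0$, so again $e_X=a(m)$. $\square$

Suppose now that $X_0=\{x_1,z_n,\bar z_n\}$ is a cluster. Write $s,t,\theta$ for its parameters, and put

$$\beta=\frac{3(2y_n)^{3/4}}{|z_n-x_1|},\qquad\Delta F=F(x_1)-F(x_1+s).$$

Removing $z_n$ removes the factors of $W_n$ coming from $y_n$, from $\{z_n,\bar z_n\}$ and from $X_0$. Therefore

$$W_n\asymp y_n^{-5/4}\Big(\frac{y_n}s\Big)^2\frac st\,W_{n-1}\asymp\frac\beta t\,W_{n-1}.\tag{4.4}$$

LEMMA 4. *For $n\ge2$ and $\theta$ small enough,*

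$$F_n=\frac\beta s\,\Delta F_{n-1}+O(\theta W_n).$$

*For $n=1$, in any half-plane coordinates, $F_1=(1+O(\theta))\frac\beta s\Delta F_0$.*

PROOF. The case $n=1$ is read off from (1.1) and (1.2).

Let $n\ge2$, and translate so that $x_1=0$. Use $[\bar z_n,z_n]$ as the last cut, and let the other cuts have their feet to the left of it. Let $u=u_n$ run over the circle $|u|=ct$, with $c$ small. Denote by $\Phi_n$ the prefactor times the integrand in (1.1), without the differentials $du_i/2\pi\mathrm i$.

We have $P'(0)=-|x_2x_3x_4|$, and the square root of $\prod_{i<n}(u-z_i)(u-\bar z_i)$ is positive at $u=0$. Comparing factors gives

$$\Phi_n=-\frac\beta3\,\Phi_{n-1}\,\frac{\Psi(u)}{u^2}\,(1+O(\theta)),\tag{4.5}$$

where

$$\Psi(u)=\prod_{k=2}^4\Big(1-\frac u{x_k}\Big)\prod_{i=2}^{n-1}\Big(1-\frac u{u_i}\Big)^3\prod_{i<n}\Big(1-\frac u{z_i}\Big)^{-3/2}\Big(1-\frac u{\bar z_i}\Big)^{-3/2}.$$

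For $u_2,\dots,u_{n-1}$ we may substitute, suitably oriented, the contours that Lemma 3 uses for $F_{n-1}$. Indeed, a homology relation on the curve for $n-1$ points holds on $\mathcal C$ modulo $a_n$, and multiples of $a_n$ do not affect the wedge product. On these contours, $\Psi$ is bounded and $\int|\Phi_{n-1}|\le CW_{n-1}$.

The table of exponents shows that

$$\Psi'(0)=3\,\partial_{x_1}\log\Phi_{n-1}.$$

Integrating (4.5) therefore gives

$$F_n=-\beta\,\partial_{x_1}F_{n-1}+O(\theta\beta W_{n-1}/t).$$

The same contours give $|\partial_{x_1}^2F_{n-1}|\le CW_{n-1}/t^2$ on $[0,s]$. Taylor's formula and (4.4) finish the proof. $\square$

**5. Lattice estimates.** We now prove the counterparts of Lemmas 3 and 4 for a sequence $\mathbf D^\delta\to\mathbf D$.

LEMMA 5. $\limsup_\delta|K_n^\delta|\le CW_n$.

PROOF. We have $|\nabla_{z_1}\cdots\nabla_{z_n}f|\le2^n$. If this quantity is nonzero, there are four arms across each ball $B(z_i,cr_i)$, and arms of exponent $a(m_X)$ across each $H_X$. These regions are disjoint for small $c$. Use independence and Section 2. $\square$

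LEMMA 6. *Let $n\ge2$, and assume Theorem 2 for $n-1$. If $\{x_1,z_n,\bar z_n\}$ is a cluster with parameter $\theta$, then*

$$\limsup_\delta|K_n^\delta-F_n|\le C\sqrt\theta\,W_n.$$

PROOF. By Lemmas 3 and 5, we may assume that $\theta$ is small. Put $r=\sqrt{st}$, and let $V_b$ be the preimage under $\phi^\delta$ of the half-disk of radius $b$ around $x_1$. Let $f'$ be the crossing indicator with $x_1$ moved to $x_1+s$. Let $g$ and $g'$ be the images of $f$ and $f'$ under $\nabla_{z_1}\cdots\nabla_{z_{n-1}}$. All bounds below concern upper limits as $\delta\to0$.

Reveal the hexagons outside $V_{t/2}$. Follow each interface that enters $V_{t/2}$ until it leaves $V_{t/2}$ or reaches $V_r$. The number $N$ of those that reach $V_r$ is odd. Let $Q$ be the unexplored component containing $V_r$, and reveal everything outside $Q$. The colors inside $Q$ are still independent and unbiased. The color along $\partial Q$ changes only at $x_1$ and at the $N$ tips.

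*The case $N=1$.* Neither the colors in $Q$ nor the displacement of $x_1$ affects the crossing. Hence $\nabla_{z_n}g=0$ and $g=g'$.

*The case $N\ge5$.* At least three arms cross $V_{t/2}\setminus V_r$, where the proof of Lemma 5 used only two. So this case contributes $O(W_nr/t)$ to $K_n^\delta$.

If $g\ne g'$, two arms cross $V_r\setminus V_{2s}$. Moreover $g\ne0$ or $g'\neq0$, which forces the arms counted in $W_{n-1}$. These all lie outside $V_{t/2}$. So the contribution to $\frac\beta s\alpha_\delta^{1-n}\mathbb E[g-g']$ is at most

$$C\,\frac\beta s\cdot\frac sr\Big(\frac rt\Big)^2W_{n-1}\le C\sqrt\theta\,W_n.$$

*The case $N=3$.* Now $Q$ is a quad. Let $f_Q$ and $f_Q'$ be its crossing indicators before and after the displacement of $x_1$. For each coloring of $z_1,\dots,z_{n-1}$, the indicator $f$ is a function of $f_Q$, and $f'$ is the same function of $f_Q'$. Hence

$$g=b_0+b_1f_Q,\qquad g'=b_0+b_1f_Q',$$

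where $b_0$ and $b_1$ are bounded and determined by the revealed hexagons.

If $b_1\ne0$, the arms counted in $W_{n-1}$ are present, and two more cross $V_{t/2}\setminus V_r$. Thus

$$\alpha_\delta^{1-n}\,\mathbb E[|b_1|;N=3]\le CW_{n-1}\,r/t.\tag{5.1}$$

By (a) and (d), given the revealed hexagons, $\alpha_\delta^{-1}\nabla_{z_n}f_Q$ has mean $F_1(Q;z_n)+o(1)$, and $f_Q-f_Q'$ has mean $\Delta F_0(Q)+o(1)$. The errors are uniform in $Q$. Otherwise we could extract a Carathéodory limit and contradict (a) or (d). If two vertices merge in that limit, all four quantities tend to 0, by (b) and the explicit formulas.

Map $\phi^\delta(Q)$ onto $\mathbb H$, fixing $x_1$ with derivative 1 and sending a boundary point outside the half-disk of radius $r$ to $\infty$. By Schwarz reflection and Koebe's theorem, the derivative is $1+O(s/r)$ within distance $2s$ of $x_1$. The other three vertices are sent to distance at least $cr$. The case $n=1$ of Lemma 4 gives

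$$F_1(Q;z_n)=(1+O(s/r))\,\frac\beta s\,\Delta F_0(Q),$$

and (1.1) gives $F_1(Q;z_n)\le C\beta/r$. By (5.1), the contributions of this case to $K_n^\delta$ and to $\frac\beta s\alpha_\delta^{1-n}\mathbb E[g-g']$ differ by at most

$$C\,W_{n-1}\,\frac rt\cdot\frac\beta r\cdot\frac sr\le C\sqrt\theta\,W_n.$$

By the induction hypothesis, $\alpha_\delta^{1-n}\mathbb E[g-g']\to\Delta F_{n-1}$. Adding the three cases and using Lemma 4 gives the result. $\square$

**6. Identification of the limit.** The local martingale of Lemma 2 can be large when the curve passes near several of the $z_i$. We control it by a conditional probability.

Fix $\mathbf D^\delta\to\mathbf D$. Choose $d$ so that the balls $B(z_i,3d)$ are disjoint and contained in $D$. Let $\mathcal A$ be the event that every $z_i$ has four alternating arms to distance $d$.

LEMMA 7. *Suppose that initial pieces $\gamma^\delta$ of the exploration path leave slit quads converging to $\mathbf D'$, with all the $z_i$ interior to $D'$. Then*

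$$W_n(\mathbf D')\le C\liminf_\delta\alpha_\delta^{-n}\,\mathbb P(\mathcal A\mid\gamma^\delta).$$

PROOF. Let $U_i$ be the component of $z_i$ in the intersection of the slit lattice domain with $B(z_i,d)$. Let $\mathcal A_i$ be the event that $z_i$ has four alternating arms in $U_i$ that reach distance $d$, except that at most one arm of each color may end instead on the side of $\gamma^\delta$ of its own color.

Such an arm can be continued along $\gamma^\delta$, so $\bigcap_i\mathcal A_i\subset\mathcal A$. Given $\gamma^\delta$, the events $\mathcal A_i$ are independent. Also, $\mathcal A_i$ holds whenever $z_i$ is pivotal in the slit quad.

Use the clusters of $\mathbf D'$. The half-circles of $H_X$ that meet the image of $U_i$ have radii in an interval, because $U_i$ is connected. Let $L_i(X)$ be the logarithmic length of this interval. We work along a subsequence that realizes the lower limit and on which these intervals converge.

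A curve from $U_i$ to $U_j$, $j\ne i$, crosses the annulus $\{d<|w-z_i|<2d\}$. So the family of such curves has bounded modulus. The half-circles whose radii fill an interval of logarithmic length $L$ have modulus $L/\pi$. The intervals for $i$ and $j$ thus overlap in bounded length, and

$$\sum_iL_i(X)\le\log(1/\theta_X)+C.\tag{6.1}$$

The half-circles of $H_X$ that miss the image of $U_i$ form at most two half-annuli. If $z_i$ is pivotal, these are crossed by arms of exponent $b_i(X)$, and these crossings are independent of $\mathcal A_i$. By (b) and (d),

$$F_1(z_i)\le C\liminf_\delta\frac{\mathbb P(\mathcal A_i\mid\gamma^\delta)}{\alpha_\delta}\prod_X\big(\theta_Xe^{L_i(X)}\big)^{b_i(X)}.$$

In view of (4.2), this says that

$$\liminf_\delta\frac{\mathbb P(\mathcal A_i\mid\gamma^\delta)}{\alpha_\delta}\ge c\,y_i^{-5/4}\prod_Xe^{-a(m_X)L_i(X)}.$$

Multiply over $i$ and use (6.1). $\square$

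PROOF OF THEOREM 2. The cases $n=0,1$ are (a) and (d). Let $n\ge2$, and assume the theorem for $n-1$. In this proof, constants may also depend on $\mathbf D$.

Couple the exploration paths so that they converge almost surely to the SLE(6) curve $\gamma$. Let $\tau$ be the first time at which $\gamma$ is within distance $\varepsilon$ of one of the $z_i$.

*Optional stopping.* As $t\uparrow T$, two marked points merge as seen from one of the $z_i$. Hence $G(\mathbf D_t)\to0$. Let $\sigma<T$ be the minimum of $\tau$ and the first time at which $G(\mathbf D_t)\le\eta$. For almost all $\varepsilon$ and $\eta$, the lattice quads at the corresponding stopping times converge to $\mathbf D_\sigma$.

Up to these times, $K_n^\delta$ evaluated in the slit quad is a martingale, because it is a conditional expectation. By (c), it is bounded uniformly in $\delta$. By Lemmas 2 and 3 and (4.3), $F_n(\mathbf D_{t\wedge\sigma})$ is a bounded martingale too.

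On $\{\sigma<\tau\}$, both terminal values are asymptotically $O(\eta\varepsilon^{-5n/4})$, by Lemmas 3 and 5 and (4.3). Apply optional stopping and Fatou's lemma, and let $\eta\to0$. We obtain

$$\limsup_\delta|K_n^\delta-F_n(\mathbf D)|\le\mathbb E[e_\tau;\tau<T],\tag{6.2}$$

where $e_\tau$ is the upper limit of the same difference in the quads slit up to time $\tau$. We always have $e_\tau\le CW_n(\mathbf D_\tau)$.

Let $z_j$ be the point approached at time $\tau$, and let $\tau'$ be the hitting time of $\overline B(z_j,\sqrt\varepsilon)$. Let $\mathcal G$ be the event that $\gamma[\tau',\tau]\subset\overline B(z_j,d)$.

*The complement of $\mathcal G$.* For small $\delta$, the lattice path visits $B(z_j,2\sqrt\varepsilon)$ and then leaves $B(z_j,d)$ without touching $z_j$. On $\mathcal A$, four further interfaces join $z_j$ to $\partial B(z_j,d)$. So six alternating arms cross the annulus with radii $2\sqrt\varepsilon$ and $d$. Lemma 7, Fatou's lemma and (c) give

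$$\mathbb E[W_n(\mathbf D_\tau);\tau<T,\mathcal G^c]\le C\limsup_\delta\frac{\alpha_4(\delta,2\sqrt\varepsilon)\,\alpha_6(2\sqrt\varepsilon,d)\,\alpha_4(\delta,d)^{n-1}}{\alpha_\delta^n}\le C\varepsilon^c.$$

In the same way,

$$\mathbb E[W_n(\mathbf D_\tau);\tau<T]\le C\limsup_\delta\alpha_\delta^{-n}\mathbb P(\mathcal A)\le C.\tag{6.3}$$

*The event $\mathcal G$.* Consider the closed sets

$$\overline B(z_j,\sqrt\varepsilon)\cup\gamma[\tau',\tau]\qquad\text{and}\qquad(\widehat{\mathbb C}\setminus D)\cup\gamma[0,\tau].$$

Their intersection $\gamma[\tau',\tau]$ is connected, and neither set separates two points of $D_\tau\setminus\overline B(z_j,d)$. By Janiszewski's theorem, all such points lie in a single component $V$ of $D_\tau\setminus\overline B(z_j,\sqrt\varepsilon)$. In particular, $V$ contains the other $z_i$ and has $x_2,x_3,x_4$ on its boundary.

The extremal distance in $D_\tau$ between $V$ and the segment $[z_j,\gamma(\tau)]$ is at least $\frac1{4\pi}\log(1/\varepsilon)$. Pass to the coordinates of Section 4 and reflect in $\mathbb R$. The image of $V$ has spherical diameter bounded below. Teichmüller's estimate for ring domains then shows that $\{x_1,z_j,\bar z_j\}$ is a cluster with $\theta\le C\varepsilon^c$. By Lemma 6,

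$$e_\tau\le C\varepsilon^{c/2}W_n(\mathbf D_\tau)\qquad\text{on }\mathcal G.$$

With (6.3), the two cases show that the right-hand side of (6.2) is at most a constant times a positive power of $\varepsilon$. Let $\varepsilon\to0$. $\square$

**7. Near-critical crossing probabilities.** The crossing probability is affine in the parameter of each hexagon. In the setting of Theorem 1, it therefore equals

$$\sum_{n\ge0}\frac{(h_\delta\alpha_\delta)^n}{n!}\sum_{z_1,\dots,z_n\text{ distinct}}K_n^\delta(z)\prod_i\lambda(z_i),\tag{7.1}$$

and $h_\delta\alpha_\delta$ is the area of a hexagon. To pass to the limit, we need a bound that is uniform in $n$ and holds near the diagonals.

Let $E$ be the set of corners and marked points of the polygon, and put

$$\ell_k=\operatorname{dist}\big(z_k,E\cup\{z_1,\dots,z_{k-1}\}\big).$$

We set $\alpha_4(\delta,\ell)=1$ for $\ell\le\delta$.

LEMMA 8. *There is a constant $C$, depending only on the marked polygon, such that*

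$$\big|\mathbb E[\nabla_{z_1}\cdots\nabla_{z_n}f]\big|\le C^n\prod_{k=1}^n\alpha_4(\delta,\ell_k).$$

PROOF. First order the points greedily, so that each $\ell_k$ is as large as possible. Then every point is within distance $r$ of $E\cup\{z_k:\ell_k>r\}$.

For any other order, the points with $\ell_k>2r$ are more than $2r$ from each other and from $E$. They are therefore no more numerous than the greedy points with $\ell_k>r$. By (c), it suffices to treat the greedy order.

Fix $c<1/4$ so small that a ball $B(z,c\operatorname{dist}(z,E))$ meets at most one side of the polygon. Consider the pairs $(k,r)$ with $r$ dyadic and $100\delta\le r\le c\ell_k$. Call such a pair *free* if no $z_i$ is at distance between $r/16$ and $r$ from $z_k$.

If $(k,r)$ is not free, the covering property at scale $r/32$ yields $z_q\ne z_k$ with $|z_q-z_k|\le2r$ and $\ell_q>r/32$. Since $\ell_k>2r$, we have $q>k$ and $\ell_q\le2r$. A given $q$ arises in this way for at most six values of $r$, and for at most one $k$ at each of them. So at most $6n$ pairs are not free.

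The annuli $\{r/4<|w-z_k|\le r/2\}$ of the free pairs are disjoint. Suppose that those of $(k,r)$ and $(k',r')$ meet, with $k\ne k'$ and $r'\le r$. Then $|z_k-z_{k'}|\le r$, so freeness gives $|z_k-z_{k'}|<r/16$. It follows that $r'\le c\min(\ell_k,\ell_{k'})\le cr/16$. The second annulus then lies in the hole of the first, a contradiction.

Merge consecutive free annuli with the same center. This gives at most $7n$ disjoint annuli, none containing a $z_i$. If $\nabla_{z_1}\cdots\nabla_{z_n}f\ne0$, each has four arms up to the scale at which it meets $\partial D$, and three half-plane arms beyond that scale.

By (b) and independence across scales, the three-arm event has exponent $2-o(1)>5/4$. So an annulus with radii $r_1<r_2$ costs at most $C\alpha_4(r_1,r_2)$. Independence and quasi-multiplicativity give the bound, since only $O(n)$ dyadic scales have been omitted. $\square$

PROOF OF THEOREM 1. Fix $b\in(5/4,2)$. By Lemma 8 and (c),

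$$|K_n^\delta(z)|\le C_b^n\prod_k(\ell_k\vee\delta)^{-b}.$$

Given $z_1,\dots,z_{k-1}$, the set where $\ell_k\le r$ has area at most $C\min(kr^2,1)$. Hence the integral, or the Riemann sum, of $(\ell_k\vee\delta)^{-b}$ over $z_k$ is at most $C_bk^{b/2}$.

Summing successively over $z_n,\dots,z_1$, we bound the $n$th term of (7.1) by

$$(C_b\|\lambda\|_\infty)^n(n!)^{b/2-1},$$

uniformly in $\delta$. These bounds are summable.

The same computation with a slightly larger exponent shows that $K_n^\delta$, viewed as a step function on $D^n$, is bounded in $L^q$ for some $q>1$. By Theorem 2, it converges almost everywhere to $F_n$, and therefore also in $L^1$. Thus (7.1) converges to (1.3), and (1.3) converges absolutely.

For constant $\lambda$, the coefficient bound shows that the sum is entire of order at most $1/(1-b/2)$. Let $b\downarrow5/4$. $\square$

We close with a question that (1.3) leaves open. As $\lambda\to\infty$, the crossing probability tends to 1, so there must be strong cancellations between the terms. We do not know how to resum the series so as to exhibit them, or to recover from it the asymptotics predicted in [7].
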